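\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}

\title{Compact quotients of $p$-adic groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group over a $p$-adic field. In rank one, Kassel showed
that the finitely generated torsion-free discrete subgroups of $G\times G$ that act
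properly and cocompactly on $G$ are the graphs of contracting homomorphisms defined
on cocompact lattices. We determine all discrete subgroups acting properly and
cocompactly when $G$ is a product of any number of groups of rank one, and when $G$
is of type $A_2$. For every almost simple $G$ of higher rank we characterize the
subgroups that are graphs. For every $G$ we show that the acting group contains a
free abelian subgroup whose rank is that of~$G$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, and let $G=\mathbf{G}(k)$, where $\mathbf G$
is a connected semisimple $k$-group of $k$-rank $r\geq1$ without anisotropic factor.
An element $\gamma=(\gamma^+,\gamma^-)$ of $G\times G$ acts on $G$ by
$\gamma\cdot g=\gamma^+g(\gamma^-)^{-1}$. We say that a subgroup $\Gamma$ of
$G\times G$ \emph{divides} $G$ if it is discrete and this action is proper and
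cocompact. The space $\Gamma\backslash G$ is then a \emph{compact quotient} of $G$.
We write $\Gamma^+$ and $\Gamma^-$ for the left and right projections of $\Gamma$.

Rank one is well understood. Over $\R$, the study begun by Kulkarni and Raymond
\cite{kr} and by Kobayashi \cite{ko89} led to a complete description
\cite{ka08,ggkw}. Over a non-archimedean field, Kassel \cite[Th.~1.1]{ka10} proved
the following. Up to exchanging left and right, a finitely generated torsion-free
group divides $G$ exactly when it is the graph of a homomorphism
$\rho:\Gamma_0\to G$, where $\Gamma_0$ is a cocompact lattice and
$\mu(\gamma)-\mu(\rho(\gamma))\to+\infty$. Here $\mu$ is the Cartan projection.

Much less is known in higher rank. Over $\R$, Kassel and Tholozan \cite{kt} proved
that a group acting properly and cocompactly is undistorted and that its action is
sharp; their description of such groups by Anosov representations requires corank
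one, which here means $r=1$. We refer to \cite{kmt} for the related existence problem.
Over $k$, an example in \cite[\S3.4]{ka10} shows that in rank two a dividing group
can be a product of two infinite subgroups of $G$. We know of no $p$-adic group of
rank $\geq2$ whose compact quotients have all been described. This raises three
questions.
\begin{enumerate}
\item For which groups of higher rank are all dividing groups graphs?
\item In general, how can one recognize those that are graphs?
\item Does the abstract group $\Gamma$ see the rank of $G$?
\end{enumerate}
We answer (1) for two families of groups, (2) for all almost simple groups, and (3)
for all groups. We never assume that $\Gamma$ is finitely generated or torsion-free,
and we make no assumption on its Zariski closure.

\subsection{Statement of the main results}

Suppose first that $G=G_1\times\dots\times G_r$, with each $G_i$ of rank one. For
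$g\in G$, let $\mu_i(g)\geq0$ be the displacement of a base point in the Bruhat--Tits
tree of $G_i$. To \emph{switch} the factor $G_i$ means to exchange its two copies in
$G\times G$. This conjugates the action by the inversion of $G_i$, so it preserves
the property of dividing $G$.

\begin{theo}\label{th:product}
Let $G=G_1\times\dots\times G_r$, where each $G_i$ has rank one. A discrete subgroup
$\Gamma$ of $G\times G$ divides $G$ if and only if, after switching some of the
factors, the following two conditions hold.
\begin{itemize}
\item[(i)] The left projection has finite kernel, and $\Gamma^+$ is a cocompact
lattice of $G$.
\item[(ii)] For every $R>0$, all but finitely many $\gamma\in\Gamma$ satisfy
$$\mu_i(\gamma^-)\leq\mu_i(\gamma^+)-R\quad\text{for at least one index } i.$$
\end{itemize}
When $\Gamma$ divides $G$, the factors to be switched can be chosen so that moreover
$\max_i\big(\mu_i(\gamma^+)-\mu_i(\gamma^-)\big)\geq c\sum_i\mu_i(\gamma^+)-C$ on
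$\Gamma$, for some $c,C>0$.
\end{theo}

For $r=1$ this is Kassel's theorem over $k$, without its two hypotheses on $\Gamma$
(see Remark~\ref{rem:charp} for positive characteristic). For $r\geq2$, the index $i$
in (ii) has to depend on $\gamma$. For instance, let $\Lambda_i$ be a cocompact
lattice of $G_i$ for $i=1,2$. Let $\rho_1:\Lambda_2\to G_1$ and
$\rho_2:\Lambda_1\to G_2$ be homomorphisms that multiply displacements by at most
$C_1$ and $C_2$, up to an additive constant. The theorem shows that the action
$$(\gamma_1,\gamma_2)\cdot(g_1,g_2)=\big(\gamma_1g_1\rho_1(\gamma_2)^{-1},\
\gamma_2g_2\rho_2(\gamma_1)^{-1}\big)$$
is proper and cocompact as soon as $C_1C_2<1$, however large $C_1$ is. Up to isogeny
and a compact factor, the example of \cite[\S3.4]{ka10} takes this form once one
factor is switched, with $\rho_1$ the inclusion and $\rho_2$ trivial.

We now turn to almost simple groups. Let $K$ be the stabilizer in $G$ of a special
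vertex of the Bruhat--Tits building.

\begin{theo}\label{th:simple}
Suppose that $\mathbf G$ is almost simple of rank $r\geq2$. If $\Gamma$ divides $G$,
then exactly one of the following holds.
\begin{itemize}
\item[(a)] Up to exchanging left and right, the left projection has finite kernel,
$\Gamma^+$ is a cocompact lattice of $G$, and $\Gamma^-$ is bounded.
\item[(b)] Each of the groups $\Gamma\cap(G\times K)$ and $\Gamma\cap(K\times G)$
contains a non-abelian free group.
\end{itemize}
Conversely, every group as in {\rm(a)} divides $G$.
\end{theo}

\begin{coro}\label{cor:A2}
Suppose that the restricted root system of $\mathbf G$ is of type $A_2$, for example
$G=\SL_3(k)$, or $G=\SL_3(D)$ for a central division algebra $D$ over $k$. Then the
groups dividing $G$ are exactly those of Theorem~\ref{th:simple}{\rm(a)}.
\end{coro}

Case (b) does occur in type $B_2$ (\S\ref{ss:example}). These results fall short of a
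description for every $G$: we do not determine the groups in case (b), and we do not
know whether this case can occur for $\SL_n(k)$ with $n\geq4$.

\subsection{Strategy of proof}

In \cite{ka10}, cocompactness is exploited through a gap in a limit set in the
boundary of a tree. We use a count instead. The translates $\gamma\cdot B$ of a
compact set $B$ cover $G$, and we bound the part of a large sphere of $G$ that each
of them can cover (Lemma~\ref{lem:cover}). If $\Gamma\cap(K\times G)$ is small, this
forces the orbit of $\Gamma^+$ to occupy a large part of the building. Decay of
matrix coefficients then shows that $\Gamma^+$ is a lattice. Matrix coefficients were
first applied to compact quotients by Margulis \cite{ma97}, and Quint \cite{qui} used
them to bound the growth of groups of infinite covolume.

For Theorem~\ref{th:product} we must also decide which factors to switch. We attach
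to $\Gamma$ a convex cone in $\R^r$. Each generic linear form that is positive on
this cone selects a side in every factor, and the count shows that all these forms
make the same selection. By duality the cone contains an orthant, and this gives
(ii). The converse is a fixed point argument. Corollary~\ref{cor:A2} comes from
combining Theorem~\ref{th:simple} with Benoist's use of the opposition involution
\cite{be96}.

\subsection{A complementary result}

Over $\R$, the group $G$ determines the virtual cohomological dimension of any
dividing group \cite{ko89}. That argument has no $p$-adic counterpart, but the
following substitute holds.

\begin{theo}\label{th:rank}
If $\Gamma$ divides $G$, then the largest rank of a free abelian subgroup of $\Gamma$
is equal to $r$.
\end{theo}

In particular, $\Gamma$ is never word hyperbolic when $r\geq2$. For a lattice acting
on one side, Theorem~\ref{th:rank} is the classical existence of periodic flats
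(compare \cite{pr}). The proof studies a direction in which $\Gamma$ comes closest to
acting improperly. This direction plays the role of the maximally stretched loop of
White and Kassel \cite[\S4]{ka10}.

\subsection{Plan of the paper}

Section~\ref{s:notation} fixes the notation. In Section~\ref{s:necessary} we draw two
general consequences of cocompactness. Theorem~\ref{th:product} is proved in
Section~\ref{s:product}, Theorem~\ref{th:simple} and Corollary~\ref{cor:A2} in
Section~\ref{s:simple}, and Theorem~\ref{th:rank} in Section~\ref{s:rank}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and reminders}\label{s:notation}

We write $x\ll y$ for $x=O(y)$, and $x\asymp y$ for $x\ll y\ll x$.

\subsection{The building and the Cartan projection}

We refer to \cite{bt} and \cite[\S2]{ka08}. Let $A$ be a maximal split torus of $G$
and $Z$ its centralizer. Let $(X,d)$ be the Bruhat--Tits building and $\aaa\subset X$
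the apartment of $A$. We view $\aaa$ as a Euclidean vector space whose origin is the
special vertex $o$ fixed by $K$. The group $Z$ acts on $\aaa$ by a lattice of
translations. A character $\omega$ of $A$ defines a linear form on $\aaa$, by
$\omega(a\cdot o)=\log|\omega(a)|$ for $a\in A$.

Choose simple roots, and let $\aaa^+$ be the closed Weyl chamber. The Cartan
projection $\mu(g)$ is the unique point of $\aaa^+$ in $Kg\cdot o$. It satisfies
\begin{equation}\label{eq:lip}
|\mu(xgy)-\mu(g)|\leq|\mu(x)|+|\mu(y)|.
\end{equation}
The Jordan projection is $\lambda(g)=\lim\mu(g^n)/n$. It vanishes exactly when $g$
has a fixed point in $X$. By the flat torus theorem \cite[II.7.1]{bh}, a discrete
subgroup isomorphic to $\Z^e$ acts by a lattice of translations on a flat of
dimension $e$, and this flat lies in a translate of $\aaa$.

Let $\delta$ be the sum of the positive roots, counted with multiplicity, and give
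$K$ Haar measure $1$. Then
\begin{equation}\label{eq:vol}
\mathrm{vol}(KgK)\asymp e^{\delta(\mu(g))}.
\end{equation}
For an Iwasawa decomposition $G=NZK$, set $\beta(nzk)=z\cdot o\in\aaa$. If $N$ is the
maximal unipotent subgroup fixing the chamber at infinity of $-\aaa^+$, then
\begin{equation}\label{eq:iwasawa}
\delta(\beta(g))\leq\delta(\mu(g))\qquad\text{and}\qquad
\int_Ke^{-\delta(\beta(kg))}\,dk=1 .
\end{equation}
The second formula says that the Poisson kernel has mass one. See \cite{mac} for
\eqref{eq:vol} and \eqref{eq:iwasawa}.

For each simple root $\alpha$, there is an irreducible representation $V_\alpha$
whose highest weight $\omega_\alpha$ is a positive multiple of the corresponding
fundamental weight and has multiplicity one \cite{ti71}. Its other weights are
$\leq\omega_\alpha-\alpha$ on $\aaa^+$. Fix an ultrametric norm on $V_\alpha$, and
let $\|g\|_\alpha$ be the operator norm. Then
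$\log\|g\|_\alpha=\omega_\alpha(\mu(g))+O(1)$, and $\omega_\alpha(\lambda(g))$ is the
logarithm of the spectral radius of $g$ on $V_\alpha$.

We use the same notation $o$, $\mu$, $\lambda$ for $G\times G$ acting on $X\times X$.
The \emph{asymptotic cone} of a subset $E$ of a vector space is the closed cone of
all limits of $v_n/t_n$, with $v_n\in E$ and $t_n\to+\infty$.

\subsection{Two lemmas on linear groups}

Since $k$ has characteristic zero, the finite subgroups of $\GL_n(k)$ have bounded
order. Consequently:
\begin{equation}\label{eq:finite}
\parbox{0.8\textwidth}{a discrete subgroup of $\GL_n(k)$ whose finitely generated
subgroups are all bounded is finite.}
\end{equation}

\begin{lem}\label{lem:solv}
Let $\Lambda$ be a discrete subgroup of $G\times G$ with no non-abelian free
subgroup. Then $\Lambda$ is virtually $\Z^e$ for some $e\geq0$, and the number of
$\gamma\in\Lambda$ with $|\mu(\gamma)|\leq T$ grows at most polynomially in $T$.
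\end{lem}

\begin{proof}
By the Tits alternative \cite{ti72}, a subgroup of finite index of $\Lambda$ is
triangular over a finite extension of $k$. The valuations of the diagonal entries
define a homomorphism from this subgroup to some $\Z^n$, of size $O(|\mu|+1)$.
Finitely many elements of its kernel can be conjugated to integral matrices by a
single diagonal matrix. So the kernel is finite by \eqref{eq:finite}.
\end{proof}

An element of a connected algebraic group $\mathbf L$ is \emph{regular} if the
connected centralizer of its semisimple part is a Cartan subgroup. Regular elements
contain a dense open set, and their centralizers are virtually nilpotent
\cite[\S12]{bor}. The next lemma is a simple form of results of
Abels--Margulis--Soifer \cite{ams} and Benoist \cite{be96,be97}.

\begin{lem}\label{lem:closing}
Let $\Lambda$ be a Zariski-dense subgroup of $\mathbf L(k)$, with $\mathbf L$
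connected, and let $U_1,\dots,U_m$ be irreducible representations of $\mathbf L$ over
$k$. There are a finite set $F\subset\Lambda$ and $c>0$ such that, for every
$\gamma\in\Lambda$:
\begin{enumerate}
\item some $f\in F$ satisfies
$\|\gamma f\gamma^{-1}\|_{U_j}\geq c\,\|\gamma\|_{U_j}\|\gamma^{-1}\|_{U_j}$ for all
$j$;
\item for some $f\in F$, the element $\gamma f$ is regular, and its spectral radius
on $U_j$ is at least $c\,\|\gamma\|_{U_j}$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
The span $\mathcal A_j$ of $\Lambda$ in $\mathrm{End}(U_j)$ is a simple algebra, on
which the trace form is nondegenerate. Take elements $x_j,y_j\in\mathcal A_j$ of norm
comparable to $1$, for each $j$. The conditions $x_jfy_j\neq0$ and
$\mathrm{tr}(x_jf)\neq0$, for all $j$, define a dense open subset $\mathbf O$ of
$\mathbf L$. Since $\Lambda\cap\mathbf O$ is Zariski-dense and $\mathbf L$ is
noetherian, there is a finite set $F_0\subset\Lambda\cap\mathbf O$ such that $gF_0$
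contains a regular element for every $g\in\mathbf L$.

For $f\in F_0$, the quantities $\|x_jfy_j\|$ and $|\mathrm{tr}(x_jf)|$ stay bounded
below when $(x_j,y_j)_j$ varies in a small neighbourhood. The lemma follows by
compactness, taking for $x_j$ and $y_j$ scalar multiples of $\gamma$ and
$\gamma^{-1}$, because the spectral radius is at least the absolute value of the
trace.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two necessary conditions for cocompactness}\label{s:necessary}

For $v=(v^+,v^-)\in\aaa\times\aaa$ and $\gamma\in G\times G$, set
$$\pi(v)=v^+-v^-\qquad\text{and}\qquad\nu(\gamma)=|\pi(\mu(\gamma))|.$$
By the criterion of Benoist \cite{be96} and Kobayashi \cite{ko96}, a discrete group
acts properly on $G$ if and only if $\nu$ tends to infinity on it. In this section
$\Gamma$ divides $G$. Its conjugates and its subgroups of finite index then divide
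$G$ as well.

\subsection{Cutting elements in half}

For $g\in G$ and $x\in X\times X$, set $\phi_g(x)=d(x^+,g\,x^-)$. This function is
$2$-Lipschitz in $x$, and \eqref{eq:lip} gives
\begin{equation}\label{eq:phi}
\nu(\gamma^{-1}\gamma')\leq\phi_g(\gamma o)+\phi_g(\gamma'o).
\end{equation}
There is a constant $C_0$ with the following two properties.
\begin{itemize}
\item[(P1)] For every $g\in G$, some $\gamma\in\Gamma$ satisfies
$\phi_g(\gamma o)\leq C_0$.
\item[(P2)] For every $h\in G\times G$ and $a\in\aaa$, some $g\in G$ satisfies
$\big|\phi_g(hx)-|\pi(x)-a|\big|\leq C_0$ for all $x\in\aaa\times\aaa$.
\end{itemize}
Indeed $\phi_g(\gamma o)=|\mu(\gamma^{-1}\cdot g)|$, so (P1) is cocompactness. For
(P2), take $g=h^+z(h^-)^{-1}$, where $z\in Z$ translates by a vector close to $a$.

Over $\R$, the last assertion of the next lemma is the sharpness theorem of Kassel
and Tholozan \cite{kt}. We claim no novelty for its transposition to buildings.

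\begin{lem}\label{lem:half}
For every $j\geq0$, each $\gamma\in\Gamma$ is a product of $2^j$ elements
$s\in\Gamma$ with $\nu(s)\leq2^{-j}\nu(\gamma)+4C_0$. Consequently $\Gamma$ is
finitely generated, and $|\mu(\gamma)|\ll\nu(\gamma)+1$ on $\Gamma$.
\end{lem}

\begin{proof}
Write $\gamma o=h\,\mu(\gamma)$ with $h\in K\times K$. Apply (P2) with
$a=\pi(\mu(\gamma))/2$. The resulting $g$ has $\phi_g\leq\nu(\gamma)/2+C_0$ at both
$o$ and $\gamma o$. Let $\gamma'$ be given by (P1). By \eqref{eq:phi}, both
$\nu(\gamma')$ and $\nu(\gamma'^{-1}\gamma)$ are at most $\nu(\gamma)/2+2C_0$. The
first assertion follows by induction on $j$.

Now take the least $j$ with $2^j\geq\nu(\gamma)$. Then $\gamma$ is a product of at
most $2\nu(\gamma)+1$ elements of the finite set
$\{s\in\Gamma:\nu(s)\leq4C_0+1\}$.
\end{proof}

Let $\CC\subset\aaa^+\times\aaa^+$ be the asymptotic cone of $\mu(\Gamma)$. It is
nonzero, and it does not change if we conjugate $\Gamma$ or pass to a subgroup of
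finite index. By Lemma~\ref{lem:half},
\begin{equation}\label{eq:sharp}
|v|\ll|\pi(v)|\qquad\text{for } v\in\CC .
\end{equation}

\begin{rema}\label{rem:charp}
Lemma~\ref{lem:half} holds over any non-archimedean local field. In rank one,
$\Gamma$ is therefore an infinite finitely generated linear group. By
\cite[Th.~1.3(2)]{ka08} it is virtually a graph over a discrete subgroup of $G$,
hence virtually free. So \cite[Th.~1.1]{ka10} applies to a subgroup of finite index
of every dividing group, in any characteristic.
\end{rema}

\subsection{A covering inequality}

Let $Q_T$ be the set of $a\in\aaa$ with $T\leq\alpha(a)\leq2T$ for all simple roots
$\alpha$. For $x,y\in G$, set
$$I_T(x,y)=\int_K(e^{-\delta}\,\mathbf 1_{Q_T})\big(\mu(xky^{-1})\big)\,dk.$$

\begin{lem}\label{lem:cover}
For all $x,y\in G$ and $T>0$,
\begin{equation}\label{eq:weight}
I_T(x,y)\leq\min\big(e^{-\delta(\mu(x))},\,e^{-\delta(\mu(y))}\big).
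\end{equation}
Moreover there are a finite set $\mathcal F\subset G$ and $C_1>1$ such that, for
large $T$,
\begin{equation}\label{eq:cover}
\sum_{\gamma\in\Gamma_T}\ \sum_{f\in\mathcal F}I_T(\gamma^+f,\gamma^-)\gg T^r,
\end{equation}
where $\Gamma_T=\{\gamma\in\Gamma:\ T/C_1\leq|\mu(\gamma)|\leq C_1T\}$.
\end{lem}

\begin{proof}
To prove \eqref{eq:weight} we discard the factor $\mathbf 1_{Q_T}$. The integral is
then symmetric in $x$ and $y$, since $\delta\circ\mu$ is invariant under inversion.
We may assume that $x\in Z$ and $x\cdot o=\mu(x)$. Then
$$\delta(\mu(xky^{-1}))\geq\delta(\beta(xky^{-1}))
=\delta(\mu(x))+\delta(\beta(ky^{-1})),$$
and \eqref{eq:iwasawa} gives the bound.

By cocompactness there is a finite set $\mathcal F$ such that the sets
$\gamma^+fK(\gamma^-)^{-1}$, for $\gamma\in\Gamma$ and $f\in\mathcal F$, cover $G$.
The integral of $(e^{-\delta}\mathbf 1_{Q_T})\circ\mu$ over such a set is
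$I_T(\gamma^+f,\gamma^-)$. By \eqref{eq:vol}, its integral over $G$ is $\asymp T^r$.
Finally, an element $g$ of this set satisfies
$\nu(\gamma)-O(1)\leq|\mu(g)|\leq2|\mu(\gamma)|+O(1)$. By Lemma~\ref{lem:half}, only
elements of $\Gamma_T$ contribute, for a suitable $C_1$.
\end{proof}

\subsection{The case of a proper projection}

Let $G^\dagger$ be the subgroup of $G$ generated by the unipotent elements. It is
normal and of finite index \cite[I.2.3]{ma91}. For $a=\mu(g)$, let $c(a)\in[0,1]$ be
the proportion of points of $Kg\cdot o$ that lie in the orbit $\Gamma^+o$.

Suppose that the closure $H$ of $\Gamma^+$ is unimodular. Let
$\xi\in L^2(H\backslash G)$ be the normalized indicator function of $H\backslash HK$.
It is a $K$-invariant unit vector, and
\begin{equation}\label{eq:coef}
\langle g\xi,\xi\rangle=c(\mu(g)).
\end{equation}
If $L^2(H\backslash G)$ has a nonzero $G^\dagger$-invariant vector, then $H$ has
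finite covolume.

\begin{prop}\label{prop:lattice}
If the left projection has finite kernel and discrete image, then $\Gamma^+$ is a
cocompact lattice of $G$.
\end{prop}

\begin{proof}
There are $O(c(a)e^{\delta(a)})$ elements $\gamma\in\Gamma$ with $\mu(\gamma^+)=a$.
So Lemma~\ref{lem:cover} gives $\sum_{|a|\leq C_1T}c(a)\gg T^r$. For fixed $D$, only
$O(T^{r-1})$ of these $a$ lie within distance $D$ of a wall. Hence there is a
sequence $z_n\in Z$ such that all simple roots tend to $+\infty$ on $z_n\cdot o$ and
$\langle z_n\xi,\xi\rangle$ is bounded below by a positive constant.

A weak limit point of $z_n\xi$ is therefore nonzero. It is fixed by the maximal
unipotent subgroup consisting of those $u$ with $z_n^{-1}uz_n\to1$. By the
Howe--Moore theorem \cite{hm}, applied to each simple factor, it is fixed by
$G^\dagger$. So $\Gamma^+$ is a lattice, and lattices of $G$ are cocompact
\cite{tam}.
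\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Products of groups of rank one}\label{s:product}

In this section $G=G_1\times\dots\times G_r$, and $X$ is a product of trees $X_i$. We
scale the metric of $X_i$ so that the sphere of radius $t$ about the base point has
$\asymp e^t$ points. Then $\aaa^+=\R_+^r$, $\mu=(\mu_1,\dots,\mu_r)$ and
$\delta\circ\mu=\sum\mu_i$. The group $G\times G$ acts on the $2r$ trees $X_i^\pm$.

In \S\S\ref{ss:cone}--\ref{ss:direct} we assume that $\Gamma$ divides $G$. It
suffices to prove the conclusions of Theorem~\ref{th:product} for a subgroup of
finite index. So we may assume that, for each of the $2r$ trees, either $\Gamma$
fixes an end, or $\Gamma$ has no finite orbit on the boundary. In the second case we
call the tree \emph{free}.

\subsection{A convex cone}\label{ss:cone}

The cone $\CC$ is not known to be convex at this stage, because of the trees with a
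fixed end. Let $\mu^0(\gamma)\in\R_+^{2r}$ be obtained from $\mu(\gamma)$ by
replacing the coordinates of these trees by $0$. Let $\Sc$ be the asymptotic cone of
$\mu^0(\Gamma)$.

\begin{lem}\label{lem:cone}
We have $\Sc+\Sc\subset\Sc$ and $\CC+\Sc\subset\CC$. In particular $\Sc$ is a convex
subcone of $\CC$.
\end{lem}

\begin{proof}
We first find a finite set $F\subset\Gamma$ such that, for all
$\gamma,\gamma'\in\Gamma$, some $f\in F$ satisfies
\begin{equation}\label{eq:generic}
\mu^0(\gamma f\gamma')=\mu^0(\gamma)+\mu^0(\gamma')+O(1).
\end{equation}
Choose two points $x,y$ in the compactification of each free tree. By a lemma of
B.~H.~Neumann, a group is not a finite union of cosets of subgroups of infinite
index. So some $f\in\Gamma$ satisfies $fy\neq x$ in every free tree where $x$ and $y$
are both ends. The Gromov products $(x|fy)_o$ then remain bounded when these points
vary slightly. Compactness gives \eqref{eq:generic}, taking $x=\gamma^{-1}o$ and
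$y=\gamma'o$.

Let $\gamma\in\Gamma$. Apply \eqref{eq:generic} to the pair $(\gamma,\gamma^{-1})$,
and then to two copies of the resulting product. We obtain
$g=\gamma f\gamma^{-1}f'$ with
$$\mu^0(g)=2\mu^0(\gamma)+O(1)\qquad\text{and}\qquad\mu^0(g^2)=2\mu^0(g)+O(1).$$
In a tree, the translation length of $g$ lies between $d(o,g^2o)-d(o,go)$ and
$d(o,go)$. In a tree with a fixed end, it equals the absolute value of the Busemann
character at $g$, hence at $ff'$, and so it is bounded. Thus
$\lambda(g)=2\mu^0(\gamma)+O(1)$, uniformly in $\gamma$.

Now let $v=\lim\mu(\gamma_n)/t_n$ be in $\CC$, and let $s>0$. Consider the elements
$\gamma_nf_ng^{\lfloor st_n\rfloor}$, with $f_n$ given by \eqref{eq:generic}. They
show that $\CC$ contains a point within $O(s)$ of $v+2s\mu^0(\gamma)$, where the
implied constant does not depend on $\gamma$. Let $s\to0$, and choose $\gamma$ so
that $2s\mu^0(\gamma)$ tends to a given point of $\Sc$. This gives
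$\CC+\Sc\subset\CC$. The same argument with $\mu^0$ in place of $\mu$ gives
$\Sc+\Sc\subset\Sc$.
\end{proof}

By \eqref{eq:sharp}, the convex cone $\pi(\Sc)\subset\R^r$ is closed and contains no
line. So the set $\mathcal P$ of linear forms that are positive on
$\pi(\Sc)\smallsetminus\{0\}$ is open and nonempty, and
\begin{equation}\label{eq:dual}
\pi(\Sc)=\{a\in\R^r:\ \ell(a)\geq0\text{ for all }\ell\in\mathcal P\}.
\end{equation}
Call $\eps\in\{+,-\}^r$ a \emph{selection} if some $\ell\in\mathcal P$ has nonzero
coefficients with signs $\eps_1,\dots,\eps_r$.

\subsection{Uniqueness of the selection}

\begin{lem}\label{lem:count}
Let $\eps$ be a selection, and let $v\in\R_+^{2r}$. The number of
$\gamma\in\Gamma_T$ with $\mu(\gamma)=v$ is
$\ll T^{2r}\exp\big(\sum_iv_i^{\eps_i}\big)$.
\end{lem}

\begin{proof}
Let $\ell\in\mathcal P$ have signs $\eps$. Let $\Lambda\subset\Gamma$ be the
stabilizer of the base points of the $r$ trees $X_i^{\eps_i}$. For
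$\gamma\in\Lambda$ we have $\ell(\pi(\mu^0(\gamma)))\leq0$. Since $\ell\circ\pi$ is
positive on $\Sc\smallsetminus\{0\}$, the set $\mu^0(\Lambda)$ is bounded.

The Busemann characters of the fixed ends define a homomorphism
$\chi:\Lambda\to\Z^m$, with $m\leq2r$ and $|\chi|\ll|\mu|$. A finitely generated
subgroup of $\ker\chi$ fixes a ray in each tree with a fixed end, and has bounded
orbits in each free tree. So $\ker\chi$ is finite by \eqref{eq:finite}.

Therefore each coset $\gamma\Lambda$ contains $O(T^{2r})$ elements of $\Gamma_T$. The
cosets containing an element of Cartan projection $v$ inject into a product of
spheres of radii $v_i^{\eps_i}$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:unique}
There is only one selection.
\end{lem}

\begin{proof}
The integral $I_T(x,y)$ is the product of the corresponding integrals $I_{T,i}(x,y)$
for the factors $G_i$. Each of them satisfies \eqref{eq:weight}. We claim that also
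\begin{equation}\label{eq:tree}
I_{T,i}(x,y)\ll e^{-(\mu_i(x)+\mu_i(y)+T)/2}.
\end{equation}
Indeed, consider the set of $k$ for which the segments $[o,x^{-1}o]$ and
$[o,ky^{-1}o]$ of $X_i$ overlap in length $j$. It has measure $\ll e^{-j}$, and on it
$\mu_i(xky^{-1})=\mu_i(x)+\mu_i(y)-2j$. Its contribution is thus
$\ll e^{j-\mu_i(x)-\mu_i(y)}$, and vanishes unless $2j\leq\mu_i(x)+\mu_i(y)-T$.
Summing over $j$ gives \eqref{eq:tree}.

Suppose that $\eps\neq\eps'$ are selections, and set
$m(v)=\frac12\sum_i\big(v_i^{\eps_i}+v_i^{\eps'_i}\big)$. We use \eqref{eq:weight} in
the factors where $\eps_i=\eps'_i$, and \eqref{eq:tree} in the others. This gives
$$I_T(\gamma^+f,\gamma^-)\ll e^{-m(\mu(\gamma))-T/2}.$$
The geometric mean of the two bounds of Lemma~\ref{lem:count} shows that
$O(T^{2r}e^{m(v)})$ elements of $\Gamma_T$ have Cartan projection $v$. There are
$O(T^{2r})$ possible values of $v$. So the sum in \eqref{eq:cover} is
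$O(T^{4r}e^{-T/2})$, a contradiction.
\end{proof}

\subsection{Proof of the direct implication of Theorem~\ref{th:product}}
\label{ss:direct}

Switch factors so that the selection is $(+,\dots,+)$. Since $\mathcal P$ is open,
Lemma~\ref{lem:unique} shows that all its elements have nonnegative coefficients. By
\eqref{eq:dual},
$$\R_+^r\subset\pi(\Sc).$$

Let $v\in\CC$ satisfy $v_i^-\geq v_i^+$ for all $i$. There is $v'\in\Sc$ with
$\pi(v')=-\pi(v)$. By Lemma~\ref{lem:cone}, $v+v'$ lies in $\CC\cap\ker\pi$, which is
$\{0\}$ by \eqref{eq:sharp}. Hence $v=0$. So the function $\max_i(v_i^+-v_i^-)$ is
positive on $\CC\smallsetminus\{0\}$. By compactness there are $c,C>0$ with
$$\max_i\big(\mu_i(\gamma^+)-\mu_i(\gamma^-)\big)\geq c\,|\mu(\gamma)|-C
\qquad\text{for all }\gamma\in\Gamma.$$
This proves (ii) and the last assertion of the theorem. It also shows that the left
projection is a proper map on $\Gamma$, so (i) follows from
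Proposition~\ref{prop:lattice}. \qed

\subsection{Proof of the converse implication of Theorem~\ref{th:product}}

Assume (i) and (ii). By (ii), $\nu$ tends to infinity on $\Gamma$, so the action is
proper. By (i), $\Gamma$ is finitely generated. To prove cocompactness we may
therefore assume that it is torsion-free, by Selberg's lemma. It then permutes the
cells of $X$ freely through its left projection. As $X$ is contractible, there is a
continuous map $f:X\to X$ with $f(\gamma^+x)=\gamma^-f(x)$. Let $D\subset X$ be a
compact set with $\Gamma^+D=X$.

Fix $g\in G$. We claim that $g\circ f$ has a fixed point. Let $B_R\subset X$ be the
product of the closed balls of radius $R$ about the base points, and let
$\mathrm{pr}_R:X\to B_R$ be the nearest point projection. The set $B_R$ is a compact
contractible polyhedron, so there is $x_R\in B_R$ with
$x_R=\mathrm{pr}_R(gf(x_R))$. In each tree, $gf(x_R)$ is then at least as far from
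the base point as $x_R$.

Write $x_R\in\gamma_R^+D$ with $\gamma_R\in\Gamma$. We get
$\mu_i(\gamma_R^-)\geq\mu_i(\gamma_R^+)-C_g$ for all $i$, with $C_g$ independent of
$R$. By (ii), the elements $\gamma_R$ lie in a finite set. So for large $R$ the point
$x_R$ is interior to $B_R$, and then $x_R=gf(x_R)$.

This equality shows that $\gamma_R^{-1}\cdot g$ belongs to the set
$\{h\in G:\ hf(D)\cap D\neq\emptyset\}$, which is compact and independent of $g$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost simple groups of higher rank}\label{s:simple}

In this section $\mathbf G$ is almost simple of rank $r\geq2$. By restriction of
scalars we assume $k=\Q_p$ in \S\S\ref{ss:simple}--\ref{ss:A2}. Lattices of $G$ have
property (T). We also use the following two theorems.
\begin{itemize}
\item \emph{Uniform decay} \cite[Th.~1.1]{oh}. There is $c_0>0$ such that
$|\langle g\xi,\xi\rangle|\ll e^{-c_0|\mu(g)|}$ for every $K$-invariant unit vector
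$\xi$ in a unitary representation of $G$ without nonzero $G^\dagger$-invariant
vector.
\item \emph{Superrigidity} \cite[VII.5.6]{ma91}. Let $\mathbf H$ be a connected
adjoint $\Q_p$-simple group. A homomorphism from a lattice of $G$ to
$\mathbf H(\Q_p)$ with unbounded and Zariski-dense image is the restriction of an
isogeny $\mathbf G\to\mathbf H$.
\end{itemize}

\subsection{Proof of Theorem~\ref{th:simple}}\label{ss:simple}

A group as in (a) clearly divides $G$, and does not satisfy (b). Let $\Gamma$ divide
$G$, and suppose that $\Lambda=\Gamma\cap(K\times G)$ has no non-abelian free
subgroup. By Lemma~\ref{lem:solv}, $\Lambda$ is virtually $\Z^e$. We prove (a) in
three steps.

\smallskip\noindent
\emph{Step 1: the closure $H$ of $\Gamma^+$ is unimodular.}
The left projection of $\Lambda$ is dense in the compact open subgroup $H\cap K$. So
for $\gamma\in\Gamma$, the modulus of $H$ at $\gamma^+$ is the ratio of the indices
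of $\Lambda\cap\gamma\Lambda\gamma^{-1}$ in $\Lambda$ and in
$\gamma\Lambda\gamma^{-1}$. Up to inversion, this ratio is the absolute value of the
determinant of the automorphism of $\Q^e$ induced by conjugation by $\gamma$. That
automorphism preserves the translation length $|\lambda(\cdot)|$, which is a
Euclidean norm by the flat torus theorem. So the ratio is $1$.

\smallskip\noindent
\emph{Step 2: $\Gamma^+$ is a lattice.}
By Lemma~\ref{lem:solv}, each coset $\gamma\Lambda$ contains $O(T^n)$ elements of
$\Gamma_T$, for some $n$. So $O(T^nc(a)e^{\delta(a)})$ elements of $\Gamma_T$ satisfy
$\mu(\gamma^+)=a$. For $\gamma\in\Gamma_T$, one of the numbers
$\delta(\mu(\gamma^\pm))$ is at least $c_1T$, for some $c_1>0$.
Lemma~\ref{lem:cover} therefore gives
$$T^r\ll T^n\sum_{|a|\leq C_1T}c(a)\,\min\big(1,\,e^{\delta(a)-c_1T}\big).$$
If $H$ had infinite covolume, then $c(a)\ll e^{-c_0|a|}$ by \eqref{eq:coef} and
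uniform decay. The right-hand side would then tend to $0$ exponentially fast. So $H$
has finite covolume.

By the Borel density theorem \cite[II.4]{ma91}, the Lie algebra of $H$ is an ideal of
that of $G$. It is abelian, because $H\cap K$ is virtually abelian. Hence it is zero,
and $\Gamma^+=H$ is a lattice. It is cocompact by \cite{tam}. In particular every
point of $\aaa^+$ lies within a bounded distance of $\mu(\Gamma^+)$.

\smallskip\noindent
\emph{Step 3: the kernel $\Lambda_0$ of the left projection is finite, and $\Gamma^-$
is bounded.}
We may assume that the Zariski closure $\mathbf L$ of $\Gamma^-$ is connected. Let
$\mathbf L'$ be the adjoint group of the quotient of $\mathbf L$ by its radical. The
image of $\Lambda_0$ in $\mathbf L'$ has a normal and virtually abelian Zariski
closure, so it is trivial. We obtain a homomorphism $\Gamma^+\to\mathbf L'(k)$ with
Zariski-dense image.

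Suppose that this image is unbounded. By superrigidity, a simple factor of
$\mathbf L'$ is isogenous to $\mathbf G$. So $\mathbf L=\mathbf G$, and
$\gamma^-=\tau(\gamma^+)$ modulo the centre, for an automorphism $\tau$ of the
adjoint group. Then $\mu(\gamma^-)=\tau_*\mu(\gamma^+)+O(1)$, where $\tau_*$ is an
isometry of $\aaa$ that permutes the simple roots. It fixes a nonzero vector
$a\in\aaa^+$. Thus $(a,a)\in\CC$, which contradicts \eqref{eq:sharp}.

So the image in $\mathbf L'(k)$ is bounded. Let $\Gamma_1$ be the set of
$\gamma\in\Gamma$ such that $|\chi(\gamma^-)|=1$ for all $k$-characters $\chi$ of
$\mathbf L$. It is a normal subgroup with abelian quotient. Its image in the quotient
of $\mathbf L$ by its unipotent radical is bounded. Hence every finitely generated
subgroup of $\Gamma_1$ has a bounded right projection. By property (T), $\Gamma_1^+$
has finite index in $\Gamma^+$ and is finitely generated. Choose a finitely generated
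subgroup $\Gamma_2\subset\Gamma_1$ with $\Gamma_2^+=\Gamma_1^+$. Then $\Gamma_2^+$ is
a cocompact lattice and $\Gamma_2^-$ is bounded.

For each $z\in\Lambda_0$, there is $\gamma\in\Gamma_2$ with
$\mu(\gamma^+)=\mu(z^-)+O(1)$. Then $\nu(\gamma z)=O(1)$. By properness $\gamma z$
lies in a fixed finite set, so $z^-$ is bounded. Thus $\Lambda_0$ is finite. It
follows that $\Gamma_2$ has finite index in $\Gamma$, and $\Gamma^-$ is bounded. \qed

\subsection{Proof of Corollary~\ref{cor:A2}}\label{ss:A2}

We must exclude case (b). In type $A_2$ we may take the two representations
$V_1,V_2$ of Section~\ref{s:notation} to be dual to each other. Let $a\in\aaa^+$ be
the unit vector with $\omega_1(a)=\omega_2(a)$.

Let $\Lambda$ be a discrete non-abelian free subgroup of $G$. We claim that there are
$g_n\in\Lambda$ with $\lambda(g_n)/|\lambda(g_n)|\to a$. We may assume that $\Lambda$
has a connected Zariski closure. Let $U_j$ be the composition factors of $V_1$ under
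this group; those of $V_2$ are their duals. Let $x\in\Lambda$ be a nontrivial
commutator, and set
$$t_n=\log\max_j\big(\|x^n\|_{U_j}\|x^{-n}\|_{U_j}\big).$$
Since $\lambda(x)\neq0$ and $x$ has determinant $1$ on each $U_j$, we have
$t_n\to+\infty$. Apply the two parts of Lemma~\ref{lem:closing} in turn, for the
$U_j$ and their duals. We obtain elements $g_n=x^nf_nx^{-n}f_n'$ with
$\omega_i(\lambda(g_n))=t_n+O(1)$ for $i=1,2$. This proves the claim.

Suppose that (b) holds. The claim gives $\gamma\in\Gamma\cap(G\times K)$ and
$\gamma'\in\Gamma\cap(K\times G)$ whose Jordan projections have directions
arbitrarily close to $(a,0)$ and $(0,a)$. Since
$\mu(\gamma^m\gamma'^{\,n})=\mu(\gamma^m)+\mu(\gamma'^{\,n})$, the cone $\CC$
contains $\R_+\lambda(\gamma)+\R_+\lambda(\gamma')$. As $\CC$ is closed, it contains
$(a,a)$. This contradicts \eqref{eq:sharp}. \qed

\subsection{An example in type $B_2$}\label{ss:example}

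The following variant of \cite[\S3.4]{ka10} shows that (b) occurs. Let $E/k$ be a
quadratic extension, $h'$ an anisotropic hermitian form on $E^2$, and
$h=h'\oplus\langle1\rangle$. The form $h$ has Witt index $1$. So the quadratic form
$Q(x)=h(x,x)$ on $k^6$ has Witt index $2$, and $G=\mathrm{SO}(Q)$ is almost simple
with restricted root system $B_2$.

Let $H_1=\mathrm U(h)$, and let $H_2$ be the stabilizer in $G$ of the last basis
vector. Neither group is compact, since quadratic forms of dimension $5$ are
isotropic. By Witt's theorem, $H_1$ acts transitively on $\{Q=1\}=G/H_2$, with
compact stabilizer $\mathrm U(h')$. So $H_1\times H_2$ acts properly and transitively
on $G$. By \cite{boh}, each $H_i$ has a cocompact lattice $\Gamma_i$. The group
$\Gamma_1\times\Gamma_2$ divides $G$, and both its projections are unbounded.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free abelian subgroups}\label{s:rank}

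In this section $G$ is arbitrary and $\Gamma$ divides $G$. We may assume that the
Zariski closure of $\Gamma$ is connected; the word \emph{regular} refers to this
closure. The letter $\alpha$ now runs over the $2r$ simple roots of $G\times G$.

\subsection{An extremal direction}

By \eqref{eq:sharp}, the set $\CC_1=\{v\in\CC:\ |\pi(v)|\leq1\}$ is compact. Its
support function is convex, hence differentiable almost everywhere. So we can choose
a form $\sigma=\sum_\alpha s_\alpha\omega_\alpha$, with all $s_\alpha>0$, that
attains its maximum $\kappa>0$ on $\CC_1$ at a single point $v_0$. Then
$|\pi(v_0)|=1$, and
\begin{equation}\label{eq:max}
\sigma(v)\leq\kappa\,|\pi(v)|\qquad\text{for all }v\in\CC.
\end{equation}

\begin{lem}\label{lem:jordan}
There are regular elements $\gamma\in\Gamma$ with $\lambda(\gamma)=tv$, where $t>0$,
$|\pi(v)|=1$, and $v$ is arbitrarily close to $v_0$.
\end{lem}

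\begin{proof}
Write $v_0=\lim\mu(\gamma_n)/t_n$ with $t_n\to+\infty$. Fix a power of two
$N>\sum_\alpha\dim V_\alpha$. By Lemma~\ref{lem:half},
$\gamma_n=\gamma_{n,1}\cdots\gamma_{n,N}$ with
$\nu(\gamma_{n,i})\leq t_n/N+o(t_n)$. After extraction, $N\mu(\gamma_{n,i})/t_n$
tends to some $v_i\in\CC_1$. Since norms are submultiplicative,
$\sum_i\sigma(v_i)\geq N\kappa$. So $v_i=v_0$ for all $i$.

Fix $\alpha$, and a basis of $V_\alpha$ adapted to a composition series under
$\Gamma$. Write each $\gamma_{n,i}$ as the sum of a block diagonal matrix $D_{n,i}$
and a strictly block triangular matrix. After extraction,
$t_n^{-1}\log(\|D_{n,i}\|/\|\gamma_{n,i}\|_\alpha)$ has a limit. Call $i$
\emph{deficient} for $\alpha$ if this limit is negative.

Suppose that at least $\dim V_\alpha$ indices are deficient, and expand the
corresponding factors of $\gamma_n$. The term containing no $D_{n,i}$ vanishes. So
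$\|\gamma_n\|_\alpha$ is exponentially smaller than
$\prod_i\|\gamma_{n,i}\|_\alpha$, which contradicts $v_i=v_0$.

Hence some index $i$ is deficient for no $\alpha$. Apply Lemma~\ref{lem:closing}(2)
to $\gamma_{n,i}$ and to the composition factors of all the $V_\alpha$. It gives
regular elements $\gamma_{n,i}f_n$ with $N\lambda(\gamma_{n,i}f_n)/t_n\to v_0$.
\end{proof}

Let $\theta=\{\alpha:\ \alpha(v_0)>0\}$, and let $M\subset G\times G$ be the standard
Levi subgroup whose simple roots are those outside $\theta$. We have an orthogonal
decomposition $\aaa\times\aaa=\aaa_\theta\oplus\aaa^\theta$, where $\aaa^\theta$ is
spanned by the coroots $\alpha^\vee$ with $\alpha\notin\theta$, and
$v_0\in\aaa_\theta$. For $b>0$, set
$$\mathcal U_b=\{u\in\aaa^\theta:\ \alpha(u)\geq0\text{ for all }\alpha\notin\theta,
\quad b/8\leq|u|\leq2b\}.$$

\begin{lem}\label{lem:corner}
There are $b>\eta>0$ such that, for every $v'\in\aaa_\theta$ with
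$|v'-v_0|\leq\eta$, the set $v'+\mathcal U_b$ lies in $\aaa^+\times\aaa^+$ and is
disjoint from $\CC$.
\end{lem}

\begin{proof}
The inclusion holds for small $b$ and $\eta$. Since $\CC$ is closed, it suffices to
prove disjointness for $v'=v_0$. A vector $u\in\mathcal U_b$ is a nonnegative
combination of the $\alpha^\vee$ with $\alpha\notin\theta$. So $\sigma(u)\gg|u|$.

If such a root $\alpha$ belongs to the left factor, then $\alpha(v_0^+)=0$, so
$\langle\pi(v_0),\pi(\alpha^\vee)\rangle=-\langle v_0^-,\alpha^\vee\rangle\leq0$. The
same inequality holds for the right factor, by symmetry. Hence
$|\pi(v_0+u)|\leq1+|u|^2$. For small $b$, the vector $v_0+u$ violates
\eqref{eq:max}.
\end{proof}

\subsection{Points of the orbit close to $M$}

Let $e_\alpha\in V_\alpha$ be a highest weight vector. Let $e_\alpha^*$ be the linear
form that equals $1$ on $e_\alpha$ and vanishes on the other weight spaces. For
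$g\in G\times G$, set
$$p_\alpha(g)=-\log\|g^{-1}e_\alpha\|\qquad\text{and}\qquad
q_\alpha(g)=\log\|e_\alpha^*\circ g\|.$$
When $g$ is replaced by $gs$, each of these numbers increases by at most
$\log\|s\|_\alpha$. If $go$ is at bounded distance from a point
$x\in\aaa\times\aaa$, both equal $\omega_\alpha(x)+O(1)$.

\begin{lem}\label{lem:step}
There is a constant $C_2$ with the following property. For every $E>0$ there is a
compact set $B\subset G\times G$ such that $g\in MB$ whenever some $s\in G\times G$
satisfies, for all $\alpha\in\theta$,
$$\alpha(\mu(s))\geq2E+C_2,\qquad
\min\big(p_\alpha(gs)-p_\alpha(g),\ q_\alpha(gs)-q_\alpha(g)\big)
\geq\log\|s\|_\alpha-E.$$
\end{lem}

\begin{proof}
Let $s=kzk'$ be a Cartan decomposition. Fix $\alpha\in\theta$, and set
$x=(gk)^{-1}e_\alpha$ and $x^*=e_\alpha^*\circ gk$, so that $x^*(x)=1$. Write
$x=x_1+x_2$ and $x^*=x_1^*+x_2^*$, where $x_1$ and $x_1^*$ are the components along
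$e_\alpha$ and $e_\alpha^*$.

The hypothesis on $p_\alpha$ gives $\|x_2\|\ll e^{E-\alpha(\mu(s))}\|x\|$. If $C_2$
is large, the hypothesis on $q_\alpha$ gives $\|x_1^*\|\gg e^{-E}\|x^*\|$. For large
$C_2$ we thus have $|x_1^*(x_1)|>|x_2^*(x_2)|$, and so
$1=|x_1^*(x_1)|\gg e^{-E}\|x^*\|\,\|x\|$.

Hence $\|g^{-1}e_\alpha\|\,\|e_\alpha^*\circ g\|\ll e^E$ for all $\alpha\in\theta$.
This says that $g^{-1}M$ lies in a compact subset of $(G\times G)/M$, viewed as the
space of pairs of opposite parabolic subgroups of the corresponding type.
\end{proof}

\begin{lem}\label{lem:central}
Let $\gamma\in\Gamma\cap M$. Suppose that $d(\gamma^no,\,ntv)$ is bounded for
$n\in\Z$, where $t>0$ and $|v-v_0|\leq\eta$. Then for every compact set $B$, the set
$\Gamma\cap MB$ lies in finitely many cosets $Z_\Gamma(\gamma)g$.
\end{lem}

\begin{proof}
Let $g=hh'\in\Gamma$, with $h\in M$ and $h'\in B$, and set $x=h^{-1}\gamma h$. The
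Cartan projection of $x^j$ in $M$ has the form $jtv'+u_j$, where $v'$ is the
component of $v$ in $\aaa_\theta$, and $u_j\in\aaa^\theta$ is dominant for $M$. The
number $|u_j|$ is the displacement of the base point by $x^j$ in the building of the
adjoint group of $M$. So
$$\big||u_{i+j}|-|u_i|\big|\leq|u_j|\qquad\text{and}\qquad
\lim|u_j|/j\leq t\eta<tb.$$
It suffices to bound $|u_1|$ independently of $g$, since $g^{-1}\gamma g$ then lies
in a finite set.

Suppose that $|u_1|$ can be arbitrarily large. Set $w(j)=\max_{i\leq j}|u_i|$, and
let $j$ be the least power of two with $w(j)\leq tbj$. Then $j\geq|u_1|/(tb)$ is
large, and $w(j)\geq w(j/2)>tbj/2$. Choose $i\leq j$ with $|u_i|=w(j)$. Both $|u_j|$
and $|u_{i+j}|$ are at most $2w(j)$, and one of them is at least $w(j)/2$. So
$u_l/(tl)\in\mathcal U_b$ for some $l\in\{j,i+j\}$.

By Lemma~\ref{lem:corner}, the vector $ltv'+u_l$ is dominant. Hence it equals
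$\mu(x^l)=\mu(g^{-1}\gamma^lg)+O(1)$. Dividing by $tl$ and passing to the limit, we
find a point of $\CC$ in $v'+\mathcal U_b$. This contradicts Lemma~\ref{lem:corner}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rank}}

Consider a subgroup of $\Gamma$ isomorphic to $\Z^e$. After conjugation, its orbit is
at finite Hausdorff distance from a linear subspace $\bb\subset\aaa\times\aaa$ of
dimension $e$. By properness, $\pi$ is injective on $\bb$. So $e\leq r$. It remains
to find a subgroup of rank $r$.

\smallskip\noindent
\emph{Choice of constants.}
Let $s_0=\min s_\alpha$ and $C_3=2\max_{\CC_1}|v|+1$. Since $v_0$ is the only
maximizer of $\sigma$, there is $\eps\in(0,1)$ such that
\begin{equation}\label{eq:eps}
v\in(1+\eps)\,\CC_1\ \text{ and }\ \sigma(v)\geq\kappa-2\eps
\quad\Longrightarrow\quad\alpha(v)\geq3\eps/s_0\ \text{ for all }\alpha\in\theta .
\end{equation}
Choose $\tau>0$ with $\tau^2<\eps$, $12\kappa\tau^2<\eps$ and
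$48\kappa C_3\tau<\eps$. By Lemma~\ref{lem:jordan}, there is a regular
$\gamma\in\Gamma$ with $\lambda(\gamma)=tv$, where
$$|\pi(v)|=1,\qquad|v-v_0|\leq\eta,\qquad\sigma(v)>(1-\tau^2)\kappa,\qquad
\alpha(v)>0\ \text{ for all }\alpha\in\theta.$$
The constants $\eps$, $\tau$, $\eta$ depend only on $\CC$ and $\sigma$, so we are
still free to conjugate $\Gamma$.

The centralizer $Z_\Gamma(\gamma)$ is virtually nilpotent, hence virtually $\Z^e$ by
Lemma~\ref{lem:solv}. After conjugation, its orbit is at finite Hausdorff distance
from a subspace $\bb\ni v$ of dimension $e$, and $d(\gamma^no,ntv)$ is bounded. The
element $\gamma$ fixes both ends of the line $\R v$, so $\gamma\in M$.

Suppose that $e<r$. Then there is a unit vector $\xi\in\aaa$ orthogonal to
$\pi(\bb)$. The idea is that a detour of relative size $\tau$ in the direction $\xi$
lengthens the axis of $\gamma$, as measured by $\nu$, only to order $\tau^2$.

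\smallskip\noindent
\emph{A chain making a detour.}
We fix a large $R$, and then let $N$ tend to infinity through powers of two. Set
$m=NR$ and $n=\lfloor m/t\rfloor$. By (P2), there is $g\in G$ with
\begin{equation}\label{eq:detour}
\phi_g(x)=|\pi(x)-\tau m\xi|+O(1)\qquad\text{for }x\in\aaa\times\aaa.
\end{equation}
By (P1), some $g_0\in\Gamma$ has $\phi_g(g_0o)\leq C_0$. Since $\xi$ is orthogonal to
$\pi(v)$, \eqref{eq:phi} gives $\nu(g_0^{-1}\gamma^{\pm n})\leq(1+\tau^2)m+O(1)$. By
Lemma~\ref{lem:half}, there is a chain
$$\gamma^{-n}=g_{-N},\ \dots,\ g_0,\ \dots,\ g_N=\gamma^n$$
in $\Gamma$ whose steps $h_i=g_i^{-1}g_{i+1}$ satisfy
$\nu(h_i)\leq(1+\tau^2)R+O(1)$. The distance from $\mu(h_i)/R$ to
$(1+\tau^2)\,\CC_1$ therefore tends to $0$ as $R\to\infty$, uniformly in $i$ and $N$.
So for large $R$,
\begin{equation}\label{eq:steps}
|\mu(h_i)|\leq C_3R\qquad\text{and}\qquad
\sum_\alpha s_\alpha\log\|h_i\|_\alpha\leq(1+2\tau^2)\kappa R .
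\end{equation}

\smallskip\noindent
\emph{Most steps are efficient.}
Set $p=\sum s_\alpha p_\alpha$ and $q=\sum s_\alpha q_\alpha$. By \eqref{eq:steps},
each step increases $p$ and $q$ by at most $(1+2\tau^2)\kappa R$. Call a step
\emph{efficient} if both increments are within $\eps R$ of this bound. Along the
whole chain, $p$ and $q$ each increase by $2m\sigma(v)+O(1)$, which exceeds
$2N(1-\tau^2)\kappa R$ for large $N$. Hence at most $12\kappa\tau^2N/\eps$ steps are
not efficient.

So there is an efficient step $h_i$ with $0\leq i\leq12\kappa\tau^2N/\eps$. By
\eqref{eq:steps} and the choice of $\tau$,
\begin{equation}\label{eq:close}
\phi_g(g_io)\leq C_0+2iC_3R\leq C_0+\tau m/2 .
\end{equation}

\smallskip\noindent
\emph{Conclusion.}
Set $E=\eps R/s_0$. Since $h_i$ is efficient, it increases each $p_\alpha$ and each
$q_\alpha$ by at least $\log\|h_i\|_\alpha-E$. Moreover
$\sigma(\mu(h_i))\geq(\kappa-\eps)R-O(1)$. If $R$ is large, \eqref{eq:eps} then gives
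$\alpha(\mu(h_i))\geq2E+C_2$ for all $\alpha\in\theta$.

By Lemma~\ref{lem:step}, $g_i\in MB$ for a compact set $B$ independent of $N$. By
Lemma~\ref{lem:central}, the distance from $g_io$ to $\bb$ is bounded independently
of $N$. But $\phi_g\geq\tau m-O(1)$ on $\bb$, by \eqref{eq:detour}. For large $N$
this contradicts \eqref{eq:close}. Hence $e=r$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
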